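\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmnonumbering}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}\newtheorem{remark}{Remark}

\title{Observability of the Schr\"odinger equation on tori with time-dependent potentials: the sharp Gevrey threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation with a time-dependent potential on a flat torus of dimension $d\geq2$. Burq and Zworski conjectured that, for $d=2$ and for every bounded potential, this equation is observable from every nonempty open set. We disprove this conjecture, and we determine exactly the Gevrey classes of potentials for which its conclusion holds.

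First, we prove observability from every nonempty open set, in every positive time, when the potential is analytic in space and merely measurable in time, or smooth in space and Gevrey of order $2$ in time. The proof is based on an averaging over phases that removes crossed terms. It turns unique continuation into exact observability, without any high-frequency analysis.

Second, for every $s>1$ we construct a real time-periodic potential, Gevrey of order $s$ in space and $s+1$ in time, with a nonzero solution vanishing at all times on a fixed open set. This set satisfies the Geometric Control Condition, and its volume fraction can be arbitrarily close to $1$. The construction also answers a question of Filippas, Laurent and L\'eautaud: the Gevrey order $2$ in their unique continuation theorem is optimal.
\end{abstract}

\noindent\textbf{Keywords:} Schr\"odinger equation, observability inequality, time-dependent potential, averaging, unique continuation, Gevrey classes.

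\medskip
\noindent\textbf{AMS classification:} 93B07, 35Q41, 35B60, 35A02.

\tableofcontents

\section{Introduction}
\subsection{Presentation of the problems}
Let $d\geq2$, let $\Gamma$ be a lattice of $\R^d$, and let $\T^d=\R^d/\Gamma$ be endowed with its flat metric and with the Lebesgue measure of total mass $1$. Given a bounded complex potential $V$, we consider the equation
\begin{equation}\label{eq}
i\partial_ty+\Delta y=V(t,x)\,y .
\end{equation}
It is \emph{observable} from an open set $\omega\subset\T^d$ in time $T>0$ if there exists $C_T>0$ such that
\begin{equation}\label{obs}
C_T\Vert y(0)\Vert_{L^2}^2\leq\int_0^T\!\!\int_\omega|y(t,x)|^2\,dx\,dt
\end{equation}
for every solution $y\in C^0([0,T];L^2(\T^d))$. The set $\omega$ satisfies the \emph{Geometric Control Condition} (GCC) if it meets all geodesic segments of some fixed length.

Burq and Zworski proved \eqref{obs} on rectangular two-dimensional tori, for every nonempty open set and every $T>0$, when $V$ is smooth and independent of time. They conjectured in \cite[Section 1]{BZ} that the same result holds for every $V\in L^\infty(\R\times\T^2;\C)$. This leads to two questions.

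\begin{quote}
\noindent\textbf{First problem (arbitrary observation sets).}
\emph{Which regularity of $V(t,x)$ ensures \eqref{obs} for every nonempty open set $\omega$ and every $T>0$?}
\end{quote}

\begin{quote}
\noindent\textbf{Second problem (large observation sets).}
\emph{Does \eqref{obs} hold for all smooth real potentials, at least for large $T$, if $\omega$ satisfies GCC and fills most of the torus?}
\end{quote}

We measure regularity in the Gevrey scale. For $p,s\geq1$, we denote by $\G^{p,s}$ the class of smooth functions on $\R\times\T^d$ (or on $\R\times\R^d$) such that, for some $C>0$,
$$
\sup|\partial_t^j\partial_x^\alpha V|\leq C^{1+j+|\alpha|}\,j!^{\,p}\,|\alpha|!^{\,s}\qquad\text{for all } j,\alpha .
$$
The index $1$ corresponds to analyticity. We use freely that these classes are stable under analytic substitutions in $x$, and that Gevrey cutoff functions of every order greater than $1$ exist.

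\subsection{Brief state of the art}
For $V=0$, GCC implies observability by a theorem of Lebeau \cite{Lebeau}. On tori any nonempty open set suffices, as shown by Haraux, Jaffard and Komornik \cite{Haraux,Jaffard,Komornik}; see \cite{LBY} for recent quantitative versions. Time-independent potentials are treated in \cite{BZ}, by Anantharaman and Maci\`a \cite{AM} in every dimension, by Bourgain, Burq and Zworski \cite{BBZ} for $V\in L^2(\T^2)$, and by Burq and Zhu \cite{BurqZhu} for further rough potentials and sets. The description of semiclassical measures in \cite{AM} allows $V$ to depend on time, but the observability theorem of that article does not.

The obstacle is unique continuation. The theory of Tataru, Robbiano--Zuily and H\"ormander \cite{Tataru95,RZ,Hor97,Tataru99} provides it for partially analytic coefficients. Filippas, Laurent and L\'eautaud \cite{FLL} proved that, for Schr\"odinger operators, Gevrey regularity of order $2$ in time is enough, and deduced an observability result in the disk. They left open the case of tori, and asked whether the order $2$ is critical.

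In the negative direction, Lascar and Zuily \cite{LZ} constructed local counterexamples to unique continuation for \eqref{eq}, with complex $C^\infty$ potentials. For the wave equation, complex counterexamples go back to Kumano-go \cite{Kumano}, and Gevrey ones are due to H\"ormander \cite{Hor00}. Recently, Liao, L\"u and Zhang \cite{LLZ} found real $C^\infty$ potentials for which the wave equation is not observable although GCC holds. To our knowledge, neither the time-dependent conjecture of \cite{BZ} nor the question of \cite{FLL} has been settled so far.

Our averaging argument resembles an idea of Privat, Tr\'elat and Zuazua \cite{PTZ}, who study the optimal location of sensors for equations without potential. They average the observability inequality over random signs of the Fourier coefficients of the data. The crossed terms then disappear, and only a diagonal quantity remains. The resulting inequality is in general weaker than the deterministic one. Here we exchange the roles of space and frequency: we attach phases to the \emph{values} of the datum, and we remove the crossed terms of a negative Sobolev norm. If the phases are characters of the torus, then by Galilean invariance the diagonal inequality that remains is \eqref{obs} itself.

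\subsection{Short description of the main results}
We solve both problems in the Gevrey scale.

\begin{thmnonumbering}
Let $d\geq2$ and $p,s\geq1$. The following statements are equivalent.
\begin{enumerate}
\item $s=1$ or $p\leq2$.
\item For every complex $V\in\G^{p,s}$, the equation \eqref{eq} is observable from every nonempty open subset of $\T^d$ in every time $T>0$.
\item For every real time-periodic $V\in\G^{p,s}$ and every open set $\omega$ satisfying GCC, the equation \eqref{eq} is observable from $\omega$ in some time.
\end{enumerate}
\end{thmnonumbering}

Section \ref{sec2} contains the averaging argument (Theorem \ref{thmaverage}). In Section \ref{sec3} we use it to solve the first problem (Theorem \ref{thmpos}), which shows that 1 implies 2. Obviously 2 implies 3. In Section \ref{sec4} we answer the second problem in the negative (Theorems \ref{thmlocal} and \ref{thmtorus}). This shows that 3 implies 1: if $s>1$ and $p>2$, then $\G^{p,s}$ contains $\G^{s'+1,s'}$ for some $s'>1$. Section \ref{sec5} gives the consequences for controllability and some open questions.

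\section{Preliminaries: averaging over Galilean boosts}\label{sec2}
\subsection{Removing the crossed terms}
Let $\Gamma^*$ be the set of $k\in\R^d$ such that $e^{ik\cdot x}$ is $\Gamma$-periodic. We write $\hat f(k)$ for the Fourier coefficients of $f$, we set $\langle k\rangle=(1+|k|^2)^{1/2}$, and we endow $H^\ell(\T^d)$ with the norm given by $\Vert f\Vert_\ell^2=\sum_k\langle k\rangle^{2\ell}|\hat f(k)|^2$.

For $\ell>d/2$, the quantity $\Vert e^{-ik\cdot x}f\Vert_{-\ell}^2$ is the integral of $e^{-ik\cdot(x-x')}f(x)\overline{f(x')}$ against a continuous kernel. Summation over $k$ cancels the crossed terms $x\neq x'$:
\begin{equation}\label{diag}
\sum_{k\in\Gamma^*}\Vert e^{-ik\cdot x}f\Vert_{-\ell}^2
=\sum_{j,k\in\Gamma^*}\langle j\rangle^{-2\ell}|\hat f(j+k)|^2=S_\ell\Vert f\Vert_{L^2}^2,
\qquad S_\ell=\sum_{j\in\Gamma^*}\langle j\rangle^{-2\ell}<\infty .
\end{equation}
This is a form of the Plancherel identity for the windowed Fourier transform.

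If $y$ solves \eqref{eq} on $\R^d$ and $k\in\R^d$, then the boosted function
\begin{equation}\label{boost}
y^{[k]}(t,x)=e^{-ik\cdot x-i|k|^2t}\,y(t,x+2kt)
\end{equation}
solves \eqref{eq} with the potential $V^{[k]}(t,x)=V(t,x+2kt)$. For $k\in\Gamma^*$, periodicity is preserved. Such boosts are also used in \cite{BurqZhu}, to move frequency clusters.

Fix $T>0$. We call a family $\mathcal V$ of potentials \emph{bounded} if, for every $\ell$, there exists $M_\ell$ such that $|\hat V(t,k)|\leq M_\ell\langle k\rangle^{-\ell}$ for all $V\in\mathcal V$, all $k$ and almost every $t\in(0,T)$. Multiplication by $e^{ik\cdot x}$ has norm $O(\langle k\rangle^{|\ell|})$ on $H^\ell$, so the potentials of a bounded family are uniformly bounded multipliers of each $H^\ell$. By Duhamel's formula and Gronwall's lemma, the solutions in $C^0([0,T];H^\ell)$ satisfy
\begin{equation}\label{energy}
\Vert y(t)\Vert_\ell\leq C_\ell\Vert y(t')\Vert_\ell\qquad\text{for all }t,t'\in[0,T].
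\end{equation}

We say that $V_n\to V$ \emph{weakly} if $\hat V_n(\cdot,k)\to\hat V(\cdot,k)$ weakly star in $L^\infty(0,T)$ for each $k$. Every bounded sequence has a weakly convergent subsequence. Finally, $V$ has the \emph{unique continuation property} if the only solution of \eqref{eq} in $C^0([0,T];H^{-d-1})$ vanishing on a nonempty open subset of $(0,T)\times\T^d$ is zero.

\begin{theorem}\label{thmaverage}
Let $\mathcal V$ be a bounded family, stable under $V\mapsto V^{[k]}$ for every $k\in\Gamma^*$. Assume that every weak limit of a sequence of $\mathcal V$ has the unique continuation property. Then, for every $\rho>0$, there exists $C>0$ such that
\begin{equation}\label{obsmin}
C\Vert y(0)\Vert_{L^2}^2\leq\int_0^T\min_{x_0\in\T^d}\int_{B(x_0,\rho)}|y(t,x)|^2\,dx\,dt
\end{equation}
for every $V\in\mathcal V$ and every solution $y\in C^0([0,T];L^2)$ of \eqref{eq}.
\end{theorem}

\subsection{Proof of Theorem \ref{thmaverage}}
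We may assume that $\rho$ is less than the injectivity radius. Let $\chi\in C_c^\infty(B(0,\rho);[0,1])$ be equal to $1$ on $B(0,\rho/2)$, and set
$$
\mathcal N(f)=\min_{x_0\in\T^d}\Vert\chi(\cdot-x_0)f\Vert_{-d-1}.
$$
This functional is Lipschitz on $H^{-d-1}$ and invariant under translations.

\begin{lemma}\label{lemweak}
For every $\eps>0$ there exists $C_\eps$ such that, for every $V\in\mathcal V$ and every solution $y\in C^0([0,T];L^2)$,
$$
\Vert y(0)\Vert_{-d-1}^2\leq C_\eps\int_0^T\mathcal N(y(t))^2\,dt+\eps\Vert y(0)\Vert_{-d}^2 .
$$
\end{lemma}

\begin{proof}
Otherwise there exist $V_n\in\mathcal V$ and corresponding solutions $y_n$ with
$$
\Vert y_n(0)\Vert_{-d-1}=1,\qquad\Vert y_n(0)\Vert_{-d}^2\leq1/\eps,\qquad\int_0^T\mathcal N(y_n(t))^2\,dt\to0 .
$$
By \eqref{energy} and the equation, $y_n$ is bounded in $C^0([0,T];H^{-d})$ and $\partial_ty_n$ is bounded in $L^\infty(0,T;H^{-d-2})$. By Ascoli's theorem we may assume that $y_n\to y$ in $C^0([0,T];H^{-d-1})$. We may also assume that $V_n\to V$ weakly. Then $V_n(y_n-y)\to0$, and
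$$
(V_n-V)y=\sum_k(\hat V_n-\hat V)(t,k)\,e^{ik\cdot x}y\longrightarrow0
$$
in the sense of distributions, by dominated convergence in $k$. Hence $y$ solves \eqref{eq} with the potential $V$, $\Vert y(0)\Vert_{-d-1}=1$, and $\mathcal N(y(t))=0$ for every $t$.

Each $y(t)$ therefore vanishes on some ball of radius $\rho/2$. Choose finitely many open balls $B_i$ of radius $\rho/4$ such that every ball of radius $\rho/2$ contains one of them. The closed sets $\{t\mid y(t)=0\text{ on }B_i\}$ cover $[0,T]$, so one of them contains an interval. Unique continuation gives $y=0$, a contradiction.
\end{proof}

We apply Lemma \ref{lemweak} to each $y^{[k]}$, $k\in\Gamma^*$. By translation invariance, $\mathcal N(y^{[k]}(t))=\mathcal N(e^{-ik\cdot x}y(t))$. A sum of minima is at most the minimum of the sums, so \eqref{diag} gives
$$
\sum_k\mathcal N(y^{[k]}(t))^2\leq S_{d+1}\min_{x_0}\Vert\chi(\cdot-x_0)y(t)\Vert_{L^2}^2 .
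$$
Summing over $k$, and using \eqref{diag} for the two other terms, we obtain
$$
S_{d+1}\Vert y(0)\Vert_{L^2}^2\leq C_\eps S_{d+1}\int_0^T\min_{x_0}\Vert\chi(\cdot-x_0)y(t)\Vert_{L^2}^2\,dt+\eps S_d\Vert y(0)\Vert_{L^2}^2 .
$$
The choice $\eps=S_{d+1}/(2S_d)$ yields \eqref{obsmin}. \qed

\section{First problem: observability from arbitrary open sets}\label{sec3}
\subsection{Main result}
We consider two assumptions on a complex potential $V\in L^\infty((0,T)\times\T^d)$.

\begin{quote}
\textbf{(A) Analyticity in space.} \emph{There exist $\mu,M>0$ such that $|\hat V(t,k)|\leq Me^{-\mu|k|}$ for all $k\in\Gamma^*$ and almost every $t$.}
\end{quote}
\begin{quote}
\textbf{(B) Gevrey regularity of order $2$ in time.} \emph{$V$ is smooth on $[0,T]\times\T^d$, and for every $\alpha$ there exists $C_\alpha$ such that $|\partial_t^j\partial_x^\alpha V|\leq C_\alpha^{j+1}j!^2$ for all $j$.}
\end{quote}

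\begin{theorem}\label{thmpos}
Let $T>0$ and $\rho>0$. If $V$ satisfies \textup{(A)} or \textup{(B)}, then \eqref{obsmin} holds for some $C>0$. In particular, \eqref{eq} is observable in time $T$ from every nonempty open set. Under \textup{(A)}, the constant depends only on $\Gamma$, $T$, $\rho$, $\mu$ and $M$.
\end{theorem}

\begin{remark}
In \eqref{obsmin} the minimum is inside the time integral. Thus the same constant works for a ball moving along any measurable path, even a path chosen with knowledge of the solution.
\end{remark}

We shall deduce Theorem \ref{thmpos} from the following uniqueness result, in which $V$ is regarded as a periodic function on $\R^d$.

\begin{proposition}\label{propUC}
Let $V$ satisfy \textup{(A)} or \textup{(B)}, and let $y\in C^0([0,T];H^{-d-1}_{\rm loc}(\R^d))$ solve \eqref{eq}. If $y=0$ on $I\times B$, where $I\subset(0,T)$ is an open interval and $B$ is an open ball, then $y=0$ on $I\times\R^d$.
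\end{proposition}

\begin{remark}
Under (B), Proposition \ref{propUC} is due to \cite{FLL}. We give a proof that covers both cases at once. It follows the principle of \cite{Tataru95,RZ,Hor97,Tataru99}: a Carleman estimate is needed only for low frequencies in the variables in which the coefficients are regular.
\end{remark}

\subsection{Proof of Theorem \ref{thmpos}}
For fixed $\mu$ and $M$, the potentials satisfying (A) form a bounded family, stable under boosts and under weak limits. They have the unique continuation property by Proposition \ref{propUC} and \eqref{energy}. Theorem \ref{thmaverage} applies.

Now let $V$ satisfy (B), and take $\mathcal V=\{V^{[k]}\mid k\in\Gamma^*\}$. This family is bounded and stable under boosts. Consider a weakly convergent sequence $V^{[k_n]}$. Its Fourier coefficients are $\hat V(t,j)e^{2itj\cdot k_n}$. After extraction, $j\cdot k_n$ has a limit in $[-\infty,+\infty]$ for every $j\in\Gamma^*$. The $j$ for which this limit is finite form a subgroup $\Gamma_0$, and the orthogonal projection of $k_n$ on the span of $\Gamma_0$ converges to some $v\in\R^d$. By the Riemann--Lebesgue lemma, the weak limit is $W^{[v]}$, where
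$$
W(t,x)=\sum_{j\in\Gamma_0}\hat V(t,j)e^{ij\cdot x}.
$$
The function $W$ is the average of the translates of $V$ over the compact group $\{x\in\T^d\mid e^{ij\cdot x}=1\text{ for all }j\in\Gamma_0\}$. Hence it satisfies (B).

Let $y$ be a solution with potential $W^{[v]}$ that vanishes on a nonempty open set. Then $y^{[-v]}$ is a solution on $\R^d$ with potential $W$, and it also vanishes on a nonempty open set. By Proposition \ref{propUC}, $y$ vanishes at some time, and so $y=0$ by \eqref{energy}. Theorem \ref{thmaverage} applies again. \qed

\subsection{Proof of Proposition \ref{propUC}}
We begin with two lemmas. Let $\Pi_m$ be the orthogonal projection of $L^2(S^{d-1})$ on the spherical harmonics of degree $m$.

\begin{lemma}\label{lemsphere}
For every $b>0$ there exist numbers $0<\varpi(m)\leq Ce^{-cm}$, with $c>0$, having the following property. For every $\xi\in\R^d$, multiplication by $\vartheta\mapsto e^{i\xi\cdot\vartheta}$ has norm at most $e^{b|\xi|}$ on $L^2(S^{d-1})$ endowed with the norm $(\sum_m\varpi(m)^2\Vert\Pi_mf\Vert_{L^2}^2)^{1/2}$.
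\end{lemma}

\begin{proof}
Let $\sinh\kappa=b$ and $\zeta=(\cosh\kappa,i\sinh\kappa,0,\dots,0)$. The orbit of $\zeta$ under $O(d)$ lies in the quadric $\{z\in\C^d\mid z\cdot z=1\}$. On this quadric, every polynomial $Q$ agrees with the finite sum of the homogeneous harmonic polynomials that extend the $\Pi_mQ$. The spaces of spherical harmonics are irreducible and pairwise inequivalent representations of $O(d)$. By Schur's lemma, there exist $w_m\geq0$ such that
$$
\Vert Q\Vert_*^2:=\int_{O(d)}|Q(g\zeta)|^2\,dg=\sum_mw_m^2\Vert\Pi_mQ\Vert_{L^2}^2 .
$$
The harmonic polynomial $(z_1-iz_2)^m$ is bounded by $1$ on $S^{d-1}$. Its modulus at $g\zeta$ is at least $e^{\kappa m/2}$ for $g$ in a fixed neighborhood of the identity. Hence $w_m\geq ce^{\kappa m/2}$.

Set $\varpi(m)=1/w_m$. The norm in the statement equals $\sup\{|\int_{S^{d-1}}fQ|\mid\Vert Q\Vert_*\leq1\}$. For this norm, multiplication by a polynomial $Q_0$ is therefore bounded by $\sup_g|Q_0(g\zeta)|$. We apply this to the Taylor polynomials of $e^{i\xi\cdot z}$ and pass to the limit, using $|\operatorname{Im}(g\zeta)|=b$.
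\end{proof}

\begin{lemma}\label{lemcarl}
Let $z_0<z_1$, $\varphi(z)=\frac12(z_1+1-z)^2$ and $\tau>0$. If $W$ is a smooth real function with $|W'|\leq\tau^2$ on $[z_0,z_1]$, then
$$
\tau^3\Vert e^{\tau\varphi}f\Vert_{L^2}^2\leq\Vert e^{\tau\varphi}(f''+Wf)\Vert_{L^2}^2
$$
for every $f\in H^2$ with compact support in $(z_0,z_1)$.
\end{lemma}

\begin{proof}
By density we may take $f$ smooth. We have $e^{\tau\varphi}(\partial_z^2+W)e^{-\tau\varphi}=S+A$, where $S=\partial_z^2+\tau^2\varphi'^2+W$ is symmetric and $A=-2\tau\varphi'\partial_z-\tau$ is skew-symmetric. Thus $\Vert(S+A)g\Vert^2\geq\langle[S,A]g,g\rangle$. Since $|\varphi'|\geq1$,
\[
[S,A]=-4\tau\partial_z^2+4\tau^3\varphi'^2+2\tau\varphi'W'\geq2\tau^3.\qedhere
\]
\end{proof}

Both lemmas extend to functions with values in a separable Hilbert space, by expansion in an orthonormal basis.

\paragraph{Reduction to a regular solution.}
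Translating the variables, we may assume that $B=B(0,2r_0)$ and $[-2\eps,2\eps]\subset I$, and it suffices to prove that $y(0)=0$. Choose $\psi\in C_c^\infty(B(0,r_0))$ with $\psi(0)\neq0$, and set
$$
U(t,x)=\psi(\cdot)\,y(t,x+\cdot)\in\mathcal K:=H^{-d-3}(\R^d).
$$
Then $U$ and its $x$-derivatives up to order two are continuous, $\partial_tU$ is locally bounded, and $U=0$ for $t\in I$, $|x|\leq r_0$. Moreover $i\partial_tU+\Delta_xU=\mathbf VU$, where $\mathbf V(t,x)$ is the operator of multiplication by $V(t,x+\cdot)$ on $\mathcal K$.

Write $x=r\vartheta$, and let $\Delta_S$ be the Laplacian of $S^{d-1}$. In case (A), set
$$
z=r,\quad F=r^{\frac{d-1}2}U,\quad\alpha=1,\quad\mathcal L=\partial_z^2+i\partial_t+z^{-2}\Big(\Delta_S-\tfrac{(d-1)(d-3)}4\Big).
$$
In case (B), set
$$
z=\log r,\quad F=r^{\frac{d-2}2}U,\quad\alpha=e^{2z},\quad\mathcal L=\partial_z^2+e^{2z}i\partial_t+\Delta_S-\tfrac{(d-2)^2}4 .
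$$
In both cases $\mathcal LF=\alpha\mathbf VF$. Fix $r_1>r_0$, and let $[z_0,z_1]$ correspond to $r_0/2\leq r\leq r_1$.

After Fourier transformation in $t$, with dual variable $\sigma$, and projection by $\Pi_m$, the operator $\mathcal L$ becomes $\partial_z^2+W_{\sigma,m}(z)$, with $W_{\sigma,m}$ real. On $[z_0,z_1]$ we have
\begin{equation}\label{Wprime}
|W_{\sigma,m}'|\leq C(1+\lambda^2),\qquad\text{where }\lambda=m\text{ in case (A) and }\lambda=|\sigma|^{1/2}\text{ in case (B)}.
\end{equation}

\paragraph{A weak norm.}
On $\mathcal H=L^2(\R\times S^{d-1};\mathcal K)$ we use a norm of the form $\tn f=\Vert\varpi(\lambda)f\Vert_{\mathcal H}$, where the spectral multiplier satisfies $0<\varpi(\lambda)\leq Ce^{-c\lambda}$. We claim that $\varpi$ can be chosen so that, uniformly in $z\in[z_0,z_1]$,
\begin{equation}\label{mult}
\tn{\mathbf Vf}+\tn{tf}\leq C\tn f\qquad\text{whenever $f$ is supported in $|t|\leq\eps$}.
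\end{equation}

In case (A), take $\varpi$ from Lemma \ref{lemsphere} with $b=\mu/(2r_1)$. We have $\mathbf V=\sum_k\hat V(t,k)e^{irk\cdot\vartheta}E_k$, where $E_k$ is the multiplication by the character of frequency $k$ on $\mathcal K$. The $k$-th term has norm $O(e^{-\mu|k|/2}\langle k\rangle^{d+3})$, which is summable. The bound on $tf$ is obvious, since the multiplier does not act on $t$.

In case (B), let $\chi_0(t)$ be a Gevrey cutoff of order $2$, equal to $1$ on $[-\eps,\eps]$ and supported in $(-2\eps,2\eps)$. Then $\chi_0\mathbf V$ and $\chi_0t$ are compactly supported Gevrey functions of $t$, of order $2$, with values in the bounded operators on $L^2(S^{d-1};\mathcal K)$. Their Fourier transforms are thus $O(e^{-2\kappa|\sigma|^{1/2}})$ for some $\kappa>0$. Take $\varpi(\lambda)=e^{-\kappa\lambda}$. Then \eqref{mult} follows from the subadditivity of $|\sigma|^{1/2}$ and Young's inequality.

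By \eqref{Wprime}, Lemma \ref{lemcarl} applies to the frequencies $\lambda\leq c\tau$ when $\tau$ is large. At the other frequencies, $\varpi(\lambda)$ is exponentially small in $\tau$. Hence, for large $\tau$,
\begin{equation}\label{carlweak}
\tau^3\int\tn{e^{\tau\varphi}f}^2\,dz\leq\int\tn{e^{\tau\varphi}\mathcal Lf}^2\,dz+Ce^{-c\tau}\int\Vert e^{\tau\varphi}f\Vert_{\mathcal H}^2\,dz
\end{equation}
for every $f$ with compact support in $\R\times(z_0,z_1)\times S^{d-1}$ and with the same regularity as $F$.

\paragraph{Conclusion.}
Let $\mathcal Q=[-\eps,\eps]\times[z_0,z_1]$ and $\Phi(t,z)=\varphi(z)-\gamma t^2$, where $\gamma$ is so large that $\Phi\leq1/2$ for $|t|=\eps$. We also have $\Phi\leq1/2$ for $z=z_1$. Suppose that
$$
\Phi_*=\sup\{\Phi(t,z)\mid(t,z)\in\mathcal Q,\ F(t,z,\cdot)\neq0\}>1/2 .
$$
Choose $\delta>0$ with $\Phi_*-2\delta>1/2$, and a smooth function $\chi$ equal to $0$ below $\Phi_*-2\delta$ and to $1$ above $\Phi_*-\delta$. Then $F_1=\chi(\Phi)F$ has compact support in the interior of $\mathcal Q$.

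We apply \eqref{carlweak} to $f=e^{-\tau(\gamma t^2+\Phi_*)}F_1$. The function $g_\tau=e^{\tau\varphi}f=e^{\tau(\Phi-\Phi_*)}F_1$ is bounded in $L^2$ uniformly in $\tau$, and
$$
e^{\tau\varphi}\mathcal Lf=\alpha(\mathbf V-2i\gamma\tau t)g_\tau+e^{\tau(\Phi-\Phi_*)}[\mathcal L,\chi(\Phi)]F .
$$
The last term is $O(e^{-\delta\tau})$ in $L^2$. By \eqref{mult}, the first term contributes at most $C\tau^2\int\tn{g_\tau}^2dz$, which is absorbed by the left-hand side of \eqref{carlweak}. Therefore $\int\tn{g_\tau}^2dz\leq Ce^{-2c_1\tau}$ for some $c_1>0$.

Let $\zeta\in L^2(z_0,z_1;\mathcal H)$ have bounded spectrum in $\lambda$; such functions are dense. Then $|\langle g_\tau,\zeta\rangle|\leq C_\zeta e^{-c_1\tau}$. Let $\nu$ be the image of the complex measure $\langle F_1,\zeta\rangle_{\mathcal K}\,dt\,dz\,d\vartheta$ under $\Phi-\Phi_*+c_1$. The function $\tau\mapsto\int e^{\tau\xi}d\nu(\xi)$ is entire, of exponential type, and bounded on the imaginary axis and on the positive real axis. By the Phragm\'en--Lindel\"of principle it is bounded in the right half-plane. By the Paley--Wiener theorem, $\nu$ vanishes on $(0,\infty)$.

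Thus the restriction of $F_1$ to $\{\Phi>\Phi_*-c_1\}$ is orthogonal to every $\zeta$, and so it is zero. This contradicts the definition of $\Phi_*$. Consequently $F=0$ on $\mathcal Q\cap\{\Phi>1/2\}$, and in particular $U(0,x)=0$ for $|x|<r_1$. Since $r_1$ is arbitrary, $y(0)=0$. \qed

\section{Second problem: invisible solutions under geometric control}\label{sec4}
\subsection{Main results}
The basic construction takes place in the plane.

\begin{theorem}\label{thmlocal}
Let $s>1$ and $\eps>0$. There exist a real potential $V\in\G^{s+1,s}$ and a smooth solution $u$ of \eqref{eq} on $\R\times\R^2$, both $2\pi$-periodic in time, such that
$$
\operatorname{supp}u=\R\times\{|x|\geq1\},\qquad(u,V)=(1,0)\ \text{ for }|x|\geq1+\eps .
$$
\end{theorem}

\begin{theorem}\label{thmtorus}
Let $d\geq2$, $s>1$ and $L\in(0,1)$. There exist an open set $\omega\subset\T^d$ satisfying GCC, of measure greater than $L$, a real potential $V\in\G^{s+1,s}$, and a nonzero smooth solution $y$ of \eqref{eq} on $\R\times\T^d$, such that
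$$
y=0\quad\text{on }\R\times\omega .
$$
Both $V$ and $y$ are $2\pi$-periodic in time. In particular, \eqref{obs} fails for every $T>0$.
\end{theorem}

\begin{remark}
Theorem \ref{thmtorus} with $d=2$ disproves the time-dependent conjecture of \cite{BZ}. In \cite{FLL}, unique continuation across noncharacteristic hypersurfaces is proved for potentials that are Gevrey of order $2$ in time. The cylinder $\{|x|=1\}$ is noncharacteristic, so by Theorem \ref{thmlocal} no larger order is admissible, even for real potentials.
\end{remark}

\begin{remark}
The proof follows the classical scheme of passing from one mode to the next in thinner and thinner layers, with Bessel modes as in \cite{Kumano}. An ordinary cutoff would produce a complex potential. We cut off only the phase of the solution, and we recover its modulus from the local conservation of mass. A parity argument shows that this modulus is periodic.
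\end{remark}

\subsection{Proof of Theorem \ref{thmlocal}}
We use the coordinates $x=e^z(\cos\theta,\sin\theta)$, in which
$$
P:=i\partial_t+\Delta=i\partial_t+e^{-2z}(\partial_z^2+\partial_\theta^2).
$$
The function $R(z)e^{i(m\theta-\sigma t)}$ is annihilated by $P$ if and only if $R''=(m^2-\sigma e^{2z})R$.

\paragraph{Choice of the modes.}
Fix $s_0\in(1,s)$ and an integer $N\geq4$ such that
\begin{equation}\label{choiceN}
s_0+\frac{7/2}{N-3/2}\leq s,
\end{equation}
and set $\eta=2^{-2N-12}$. Let $k_0$ be a large integer, which will be increased finitely many times. The positive constants $c,C$ are independent of $k$ and $k_0$. The notation $o(1)$ refers to $k_0\to\infty$, uniformly in $k\geq k_0$. For $k\geq k_0$, set
$$
\delta_k=2^{-k},\qquad\tau_k=\delta_k^{1/2-N},\qquad\Lambda_k=\tau_k\delta_k,\qquad I_k=[(1-4\eta)\delta_k,(1-\eta)\delta_k].
$$
We define the integers
$$
m_{k_0}=0,\quad\sigma_{k_0}=-\tau_{k_0}^2,\qquad\text{and}\qquad m_k=\delta_k^{-N},\quad\sigma_k=\lfloor m_k^2e^{-2\delta_k}\rfloor\quad\text{for }k>k_0,
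$$
and the functions $q_k(z)=m_k^2-\sigma_ke^{2z}$. For complex $z$ with $|z|\leq2\delta_k$, we have $|q_k'|\leq C\tau_k^2/\delta_k$ and
\begin{equation}\label{qk}
q_k(z)=2\tau_k^2\big(1-z/\delta_k+o(1)\big)\quad(k>k_0),\qquad q_{k_0}(z)=\tau_{k_0}^2(1+o(1)).
\end{equation}
Consider the decreasing sequence of triangles
$$
\mathcal T_k=\{z\in\C\mid0\leq\operatorname{Re}z\leq(1-\eta/2)\delta_k,\ |\operatorname{Im}z|\leq2\delta_k\operatorname{Re}z\}.
$$
The triangle $\mathcal T_k$ contains the complex $\delta_k^2$-neighborhood of $I_k$.

\begin{lemma}\label{lemriccati}
The equation $R''=q_kR$ has an entire solution $R_k$, positive on $\mathcal T_k\cap\R$ and without zeros in $\mathcal T_k$, such that $h_k=R_k'/R_k$ satisfies
$$
|h_k|\leq C\tau_k\ \text{ on }\mathcal T_k,\qquad\tfrac12\sqrt{q_k}\leq h_k\leq\tfrac32\sqrt{q_k}\ \text{ on }\mathcal T_k\cap\R .
$$
\end{lemma}

\begin{proof}
We drop the index $k$. By \eqref{qk}, on $\mathcal T$ we have $c\tau^2\leq|q|\leq C\tau^2$, $\arg q=o(1)$ and $|q'|/|q|^{3/2}\leq C/\Lambda=o(1)$. Take $R(0)=1$ and $R'(0)=\sqrt{q(0)}$, and write $h=\sqrt q\,(1+g)$. Then $g(0)=0$, and the equation $h'=q-h^2$ becomes
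$$
g'=-\sqrt q\,(2g+g^2)-\frac{q'}{2q}(1+g).
$$
Follow a ray of $\mathcal T$ issued from $0$; its direction is $1+o(1)$. At a point where $|g|=1/2$, the derivative of $|g|$ along the ray is at most $|q|^{1/2}(-1+\frac14+o(1))<0$. Hence $|g|<1/2$ on $\mathcal T$. In particular $R$ has no zero there, since a zero would be a pole of $g$.
\end{proof}

Let $\zeta_k$ be the midpoint of $I_k$. We multiply the $R_k$ by positive constants so that $R_{k_0}(\zeta_{k_0})=1$ and $R_k(\zeta_k)=R_{k-1}(\zeta_k)$ for $k>k_0$. We set $u_k=R_k(z)e^{i(m_k\theta-\sigma_kt)}$, so that $Pu_k=0$.

Let $k>k_0$. On $I_k$, \eqref{qk} gives $q_k\leq9\eta\tau_k^2$ and $q_{k-1}\geq\tau_{k-1}^2/4$. Since $\tau_{k-1}\geq2^{-N}\tau_k$, it follows that
\begin{equation}\label{gap}
\Big(\log\frac{R_{k-1}}{R_k}\Big)'\geq\Big(2^{-N-2}-\tfrac92\sqrt\eta\Big)\tau_k\geq2^{-N-3}\tau_k\qquad\text{on }I_k .
\end{equation}
Divide $I_k$ into three equal intervals. By \eqref{gap}, $R_{k-1}/R_k\leq e^{-c\Lambda_k}$ on the left third, and $R_k/R_{k-1}\leq e^{-c\Lambda_k}$ on the right third.

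\paragraph{Removing the smaller mode with a real potential.}
Let $K$ be the left or the right third of $I_k$. Among $u_k$ and $u_{k-1}$, let $u_+=Re^{i(m\theta-\sigma t)}$ be the larger mode on $K$, and let $u_-=\tilde Re^{i(\tilde m\theta-\tilde\sigma t)}$ be the smaller one. We write $q,\tilde q$ for the corresponding coefficients and $h=R'/R$. Set
$$
n=\tilde m-m,\qquad\nu=\tilde\sigma-\sigma,\qquad\phi=n\theta-\nu t .
$$
Then $m_k/2\leq|n|\leq m_k$ and $|\nu|\leq2m_k^2$.

We introduce the scaled derivatives $D=(D_1,D_2)=(\delta_k^2\partial_z,\,m_k\delta_k^2\partial_\phi)$. A function $f(z,\phi)$ on $K\times\R$, depending on $k$, is called \emph{moderate}, respectively \emph{negligible}, if for all $\alpha$
$$
|D^\alpha f|\leq m_k^C\,C^{|\alpha|}|\alpha|!^{s_0},\qquad\text{respectively}\qquad|D^\alpha f|\leq e^{-c\Lambda_k}C^{|\alpha|}|\alpha|!^{s_0}.
$$
Note that $\Lambda_k$ is a fixed positive power of $m_k$. Both classes are stable under sums, products, $\partial_z$ and $\partial_\phi$, and the product of a moderate function and a negligible one is negligible. If $f$ is negligible, then so is $(1+f)^{-1}-1$. To see this, sum the Neumann series in the algebra norm $\sum_\alpha\varrho^{|\alpha|}\alpha!^{-s_0}\sup|D^\alpha f|$, with $\varrho$ small and fixed.

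\begin{lemma}\label{lemglue}
There exists a negligible function $f(z,\phi)$, $2\pi$-periodic in $\phi$, such that $v=u_+e^f$ has the following properties:
\begin{itemize}
\item $v=u_++u_-$ for $z$ near the center of $K$;
\item $v=u_+$ for $z$ near the endpoints of $K$;
\item $Pv/v$ is a real and negligible function of $(z,\phi)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: the transport equation.} Let $\mathcal O$ be the complex set defined by $\operatorname{dist}(z,K)\leq\delta_k^2$ and $|\operatorname{Im}\phi|\leq m_k\delta_k^2$. We have $\tau_k\delta_k^2=\Lambda_k\delta_k$ and $m_k\delta_k^2=\Lambda_k\delta_k^{1/2}$. By Lemma \ref{lemriccati}, the ratio $w=u_-/u_+=(\tilde R/R)(z)e^{i\phi}$ therefore satisfies
$$
|w|\leq\exp\big(-c\Lambda_k+C\tau_k\delta_k^2+m_k\delta_k^2\big)\leq e^{-c\Lambda_k/2}\qquad\text{on }\mathcal O .
$$
On $K\times\R$, write $\log(1+w)=a_0+ib_0$ with $a_0,b_0$ real. By Cauchy's estimates these functions are negligible. They are $2\pi$-periodic in $\phi$, and $b_0$ is odd in $\phi$.

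For $v=u_+e^f$, a direct computation gives
\begin{equation}\label{Pv}
e^{2z}\frac{Pv}v=f_{zz}+f_z^2+2hf_z+n^2(f_{\phi\phi}+f_\phi^2)+2i\beta f_\phi,
\end{equation}
where
$$
2\beta=2mn-\nu e^{2z}=-n^2+\tilde q-q .
$$
On $\mathcal O$ we have $|q|+|\tilde q|\leq Cm_k^2\delta_k$, and hence $2\beta=-n^2(1+o(1))$. By Cauchy's estimates, $h$, $\beta$, $1/\beta$ and $e^{-2z}$ are moderate.

Let $\chi(z)$ be an affine rescaling of a fixed real Gevrey cutoff of order $s_0$, supported in the interior of $K$ and equal to $1$ on its middle half. We set $b=\chi b_0$ and look for $f=a+ib$ with $a$ real. The imaginary part of \eqref{Pv} vanishes if and only if
\begin{equation}\label{transport}
a_\phi+Fa_z=G,\qquad F=\frac{b_z}{\beta+n^2b_\phi},\qquad G=-\frac{b_{zz}+2hb_z+n^2b_{\phi\phi}}{2(\beta+n^2b_\phi)} .
\end{equation}
The functions $F$ and $G$ are real and negligible. They are odd and $2\pi$-periodic in $\phi$, and they vanish for $z\notin\operatorname{supp}\chi$. We extend them by zero to $\R^2$, and we define $a$ as the solution of \eqref{transport} such that $a(z,0)=\chi(z)a_0(z,0)$.

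\medskip
\emph{Step 2: periodicity and matching.} The characteristic system of \eqref{transport} is
$$
Z'=F(Z,\phi),\qquad Y'=G(Z,\phi),\qquad\text{where }Y(\phi)=a(Z(\phi),\phi).
$$
Since $F$ and $G$ are odd in $\phi$, every solution is even, by uniqueness. It thus takes the same value at $-\pi$ and at $\pi$, and so it is $2\pi$-periodic. Hence $a$ is $2\pi$-periodic in $\phi$.

For $z\notin\operatorname{supp}\chi$ the characteristics are constant, and $a=b=0$. Along any characteristic, $Z$ varies by at most $2\pi\sup|F|=o(\delta_k)$. So the characteristics passing near the center of $K$ remain in the interior of its middle half. There $b=b_0$, and $a_0$ solves \eqref{transport} because $P(u_++u_-)=0$. Therefore $f=\log(1+w)$ near the center of $K$.

\medskip
\emph{Step 3: $a$ is negligible.} For $0\leq\lambda\leq1$ and $|\phi|\leq\pi$, set $A_\lambda(z,\phi)=a(z,\lambda\phi)$. Then
$$
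\partial_\lambda A_\lambda+F_\lambda D_1A_\lambda=G_\lambda,\qquad F_\lambda=\delta_k^{-2}\phi F(z,\lambda\phi),\qquad G_\lambda=\phi G(z,\lambda\phi).
$$
The derivatives $D^\alpha$ of $F_\lambda$, $G_\lambda$ and $A_0$ are bounded by $\eps_kC^{|\alpha|}|\alpha|!^{s_0}$, with $\eps_k=e^{-c\Lambda_k}$, uniformly in $\lambda$. With this constant $C$, set
$$
E_j(\lambda)=\max_{|\alpha|\leq j}\frac{\sup|D^\alpha A_\lambda|}{(2C)^{|\alpha|}|\alpha|!^{s_0}} .
$$
Let $|\alpha|=l\leq j$. For $1\leq i\leq l$ we have $i!\,(l-i+1)!\leq l!$, and hence
$$
\binom li\,i!^{s_0}(l-i+1)!^{s_0}\leq l\cdot l!^{s_0}.
$$
By the Leibniz formula,
$$
\big|[D^\alpha,F_\lambda]D_1A_\lambda\big|\leq\eps_k\,l\cdot l!^{s_0}\sum_{i=1}^lC^i(2C)^{l-i+1}E_j(\lambda)\leq2C\eps_k\,j\,(2C)^l\,l!^{s_0}E_j(\lambda).
$$
Integrating the equation for $D^\alpha A_\lambda$ along its characteristics, we get
$$
E_j(\lambda)\leq2\eps_k+2C\eps_kj\int_0^\lambda E_j(\lambda')\,d\lambda' .
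$$
By Gronwall's lemma, $E_j(1)\leq2\eps_ke^{2Cj}$. Thus $a$ is negligible, and so is $f$. Finally, $Pv/v$ is real by \eqref{transport} and negligible by \eqref{Pv}.
\end{proof}

\paragraph{Assembling the solution.}
We define $u$ for $z\leq\delta_{k_0}/2$ as follows.
\begin{itemize}
\item For $z\leq0$, we set $u=0$.
\item Between $I_{k+1}$ and $I_k$, with $k\geq k_0$, we set $u=u_k$.
\item On $I_k$, with $k>k_0$, we set $u=u_k+u_{k-1}$ between the centers of the two outer thirds. On each of the two remaining subintervals, $u$ is the corresponding function $v$ of Lemma \ref{lemglue}.
\end{itemize}
We set $V=Pv/v$ on these last subintervals and $V=0$ elsewhere. By Lemma \ref{lemglue}, the definitions agree near each junction. Hence, for $z>0$, the functions $u$ and $V$ are smooth and $2\pi$-periodic in $t$ and $\theta$, the potential $V$ is real, and $Pu=Vu$. In this region, $u$ can vanish only where $z=\zeta_k$ for some $k$, by \eqref{gap}.

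Let us check that $u$ is smooth across $z=0$. The $R_k$ are increasing on $\mathcal T_k\cap\R$, so the sequence $R_k(\zeta_k)$ decreases and is at most $1$. Since $h_{k-1}\geq c\tau_k$ and $\zeta_{k-1}-\delta_k\geq\delta_k/2$, we get $R_{k-1}(\delta_k)\leq e^{-c\Lambda_k}$. Moreover $R_k\leq R_{k-1}$ at the right endpoint of $I_k$. So both $R_k$ and $R_{k-1}$ are at most $e^{-c\Lambda_k}$ on $[0,(1-\eta)\delta_k]$. By the differential equation of the profiles and by Lemmas \ref{lemriccati} and \ref{lemglue}, each derivative of $u$ costs at most a power of $m_k$. Hence all derivatives of $u$ tend to $0$ as $z\downarrow0$.

Next we estimate $V$. On functions of $(z,\phi)$ we have $\partial_\theta=n\partial_\phi$ and $\partial_t=-\nu\partial_\phi$. Since $Pv/v$ is negligible, on $I_k$
$$
|\partial_t^j\partial_{z,\theta}^\alpha V|\leq e^{-c\Lambda_k}\,C^{j+|\alpha|}\,\big(j!\,|\alpha|!\big)^{s_0}\,\delta_k^{-(N+2)j-2|\alpha|}.
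$$
We have $\delta_k^{-1}=\Lambda_k^{1/(N-3/2)}$, and $\Lambda^{\gamma j}e^{-c\Lambda/4}\leq C_\gamma^j\,j!^\gamma$ for all $\Lambda,\gamma>0$. By \eqref{choiceN}, it follows that
$$
|\partial_t^j\partial_{z,\theta}^\alpha V|\leq e^{-c\Lambda_k/2}\,C^{j+|\alpha|}\,j!^{\,s+1}\,|\alpha|!^{\,s}\qquad\text{on }I_k .
$$
Thus $V$ is smooth across $z=0$ and satisfies the estimates defining $\G^{s+1,s}$.

For $z\geq\delta_{k_0}/2$, set $u=\Psi(z)e^{-i\sigma_{k_0}t}$. Here $\Psi$ is a positive Gevrey function of order $s$, equal to $R_{k_0}$ near $\delta_{k_0}/2$ and to $1$ for $z\geq\delta_{k_0}$. The corresponding potential $V=\sigma_{k_0}+e^{-2z}\Psi''/\Psi$ is real, time-independent and Gevrey of order $s$, and it vanishes near $z=\delta_{k_0}/2$. Finally, we replace $(u,V)$ with $(e^{i\sigma_{k_0}t}u,\,V-\sigma_{k_0})$. If $k_0$ is so large that $e^{\delta_{k_0}}\leq1+\eps$, this pair has all the required properties. \qed

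\subsection{Proof of Theorem \ref{thmtorus}}
The passage from a planar solution to higher dimensions by rotation, followed by a packing that blocks all geodesics, is borrowed from the work of Liao, L\"u and Zhang \cite{LLZ} on waves.

\paragraph{A building block in $\R^d$.}
If $d=2$, let $\Theta$ be the closed unit disk. If $d\geq3$, write $x=(x_1,x')$ and let $\Theta=\{x\mid x_1^2+(|x'|-3)^2\leq1\}$. In both cases $\Theta$ contains a ball of radius $1$ and lies in the concentric closed ball of radius $7$.

We claim that, for every $\eps\in(0,1/2)$, there exist a real potential $\tilde V\in\G^{s+1,s}$ and a smooth solution $\tilde u$ on $\R\times\R^d$, both $2\pi$-periodic in time, such that
\begin{equation}\label{block}
\tilde u=0\ \text{ on }\R\times\Theta,\qquad(\tilde u,\tilde V)=(1,0)\ \text{ where }\operatorname{dist}(x,\Theta)\geq2\eps .
\end{equation}
For $d=2$ this follows from Theorem \ref{thmlocal}. For $d\geq3$, let $(u,V)$ be the pair given by that theorem. Choose a positive Gevrey function $\Psi$ of order $s$ on $\R^d$, equal to $|x'|^{-(d-2)/2}$ near $\{\operatorname{dist}(x,\Theta)\leq\eps\}$ and to $1$ on $\{\operatorname{dist}(x,\Theta)\geq2\eps\}$. Set
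$$
\tilde u=\Psi(x)\,u(t,x_1,|x'|-3),\qquad\tilde V=V(t,x_1,|x'|-3)+\Delta\Psi/\Psi .
$$
The terms of $\Delta\tilde u$ containing a first derivative of $u$ cancel where $\Psi=|x'|^{-(d-2)/2}$, and they vanish elsewhere because $u=1$ there. This proves the claim.

\paragraph{Placing the blocks.}
\begin{lemma}\label{lempack}
For every sufficiently small $\rho>0$, there exists a finite subset of $\T^d$, with mutual distances greater than $15\rho$, such that the union of the open balls of radius $\rho$ centered at its points satisfies GCC.
\end{lemma}

\begin{proof}
Take a Poisson point process of intensity $\rho^{-d}$, and keep only the points having no other point within distance $15\rho$. For $x\in\T^d$, consider the event that $B(x,\rho/2)$ contains exactly one point of the process and that $B(x,16\rho)$ contains no other. On this event the point is kept. Its probability $p_0>0$ does not depend on $x$ or $\rho$.

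Fix $\ell>0$ less than the injectivity radius. A geodesic segment of length $\ell$ contains at least $c/\rho$ points $x$ for which the balls $B(x,16\rho)$ are disjoint. By independence, the probability that no kept point is at distance less than $\rho/2$ from the segment is at most $(1-p_0)^{c/\rho}$. There is a family of $O(\rho^{-2d})$ such segments approximating every other one within Hausdorff distance $\rho/2$. Since $\rho^{-2d}(1-p_0)^{c/\rho}\to0$, a union bound concludes the proof.
\end{proof}

Apply Lemma \ref{lempack} with $1/\rho$ a large integer. Around each of the resulting balls, place a translate of $\rho\Theta$ containing it. These copies are pairwise disjoint, and the union of their interiors satisfies GCC. By Vitali's covering theorem for regular families of closed sets, we can add finitely many further disjoint copies of $\Theta$, scaled by reciprocals of integers, so that the total measure exceeds $L$. We obtain disjoint embedded sets $x_i+n_i^{-1}\Theta$, where the $n_i$ are positive integers. Let $\omega$ be the union of their interiors.

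Choose $\eps$ so small that the closed $2\eps$-neighborhoods of these sets are still disjoint and embedded. In the $i$-th neighborhood, set
$$
y(t,x)=\tilde u\big(n_i^2t,n_i(x-x_i)\big),\qquad V(t,x)=n_i^2\,\tilde V\big(n_i^2t,n_i(x-x_i)\big),
$$
and set $(y,V)=(1,0)$ elsewhere. By \eqref{block}, this pair has all the properties stated in the theorem. \qed

\section{Further comments}\label{sec5}
\subsection{Consequences for controllability}
Consider the controlled equation
$$
i\partial_tw+\Delta w=V(t,x)w+\mathbf 1_\omega f,\qquad f\in L^2((0,T)\times\T^d).
$$
By the Hilbert Uniqueness Method \cite{Lions}, it is exactly controllable in $L^2(\T^d)$ in time $T$ if and only if \eqref{obs} holds for the potential $\overline V$. Assumptions (A) and (B) are invariant under conjugation. Under either of them, Theorem \ref{thmpos} thus gives exact controllability from every nonempty open set in every positive time.

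For the data of Theorem \ref{thmtorus}, the quantity $\int_{\T^d}w\,\overline y\,dx$ is constant in time whatever the control. Hence even approximate controllability fails, in every time.

\subsection{Open questions}
Our classification concerns the regularity of the potential. We have not characterized the open sets that observe \eqref{eq} for all bounded time-dependent potentials; Theorem \ref{thmtorus} shows that GCC and a large measure together are not sufficient. Also, Lemma \ref{lemweak} is proved by compactness, so we obtain no explicit dependence of the constant in \eqref{obsmin} on $T$ and $\rho$. Since the averaging step is explicit, any quantitative form of that lemma would provide one.

\end{document}
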